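\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\subjclass[2020]{58J35, 43A80, 60J60, 35H10}
\keywords{Heat kernel, gradient estimate, logarithmic Sobolev inequality, step-two groups}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbf N}
\newcommand{\UU}{\mathcal U}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Dimension-free gradient estimates]{Dimension-free gradient estimates and logarithmic Sobolev inequalities on step-two groups}
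\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On step-two nilpotent Lie groups whose commutator has dimension $m$, we give heat kernel estimates that are uniform in the number of generators, and we prove the gradient inequality $|\nabla P_hf|\le K P_h|\nabla f|$ with $K\le Cm^{20}$. No bound below $\sqrt m$ is possible in general, while on generalized Heisenberg-type groups $K$ is bounded by an absolute constant. As a consequence, the hypoelliptic heat kernel measure of every infinite-dimensional Heisenberg-like group satisfies the logarithmic Sobolev and Gaussian isoperimetric inequalities for the horizontal gradient.
\end{abstract}

\maketitle

\section{Introduction}

Gradient bounds for hypoelliptic heat semigroups have been studied since the work of Driver and Melcher \cite{DM05}. Let $Y_1,\dots,Y_q$ be left-invariant vector fields on a Lie group, and write $\nabla f=(Y_1f,\dots,Y_qf)$ and $P_h=\exp(\frac h2\sum Y_i^2)$. One asks for a constant $K$ such that
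\begin{equation}\label{eq-grad}
|\nabla P_hf|\le K\,P_h|\nabla f|,\qquad h>0 .
\end{equation}
This inequality takes the place of a lower Ricci bound. It implies the logarithmic Sobolev and Gaussian isoperimetric inequalities for the heat kernel, with constants that depend only on $K$; see \cite{BBBC08}.

H.-Q. Li \cite{Li06} proved \eqref{eq-grad} on the Heisenberg group. It was extended to H-type groups in \cite{E10,HL10}, to nonisotropic Heisenberg groups in \cite{LZ19}, and to further step-two groups in \cite{MZ24}. The weaker $L^p$ versions, $p>1$, hold on nilpotent groups \cite{M08}. In these works the constant depends on the group.

The question we address is whether the constant is independent of the dimension. It matters most for the infinite-dimensional Heisenberg-like groups of Driver and Gordina \cite{DG08}, which have infinitely many generators and a commutator of finite dimension $m$. Their hypoelliptic heat kernel measures are quasi-invariant and smooth, and satisfy reverse functional inequalities \cite{BGM13,DEM16}. Gordina and Luo \cite{GL22} proved the logarithmic Sobolev inequality for the horizontal gradient when $m=1$. They tensorize, using the fact that one skew-symmetric matrix splits into $2\times2$ blocks. Two or more matrices need not split into blocks of bounded size, and as far as we know the problem has remained open for general groups with $m\ge2$.

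We solve it for every $m$. Theorem \ref{thm-main} gives \eqref{eq-grad} on all step-two groups with a constant that is polynomial in $m$ and depends on nothing else, and with an absolute constant on generalized H-type groups. Proposition \ref{prop-low} shows that polynomial growth in $m$ does occur. The infinite-dimensional statement is Corollary \ref{cor-inf}.

Our kernel bounds are analogous to the uniform volume estimate of Bi and Li \cite{BL26} on generalized H-type groups; see \cite{BZ26,EGS26} for later work on uniform doubling. They separate a Euclidean factor, which carries the large dimension, from the vertical fibres, whose size is an $m\times m$ determinant. They remove the anisotropy by a convexity argument that reduces to extreme points. They also use Li's formula \cite{Li21} for the squared distance, a maximum of a concave function over a ball of the operator norm. A similar structure appears in the heat kernel of an arbitrary step-two group. Once the Gaussian factor is divided out, the kernel is governed by an $m\times m$ determinant and by such a maximum (Theorem \ref{thm-ker}).

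To pass from the kernel to \eqref{eq-grad}, we treat a central region by commutators, as in \cite{DM05,BBBC08}, and the tails by a $U$-bound in the sense of \cite{HZ10,IKZ11}.

Section \ref{sec-set} contains the setting and the statements. The kernel estimates are proved in Section \ref{sec-ker} and applied in Section \ref{sec-grad}.

\section{Settings and statement of results}\label{sec-set}

\subsection{Notation}
We write $|\cdot|$ for Euclidean norms, and $\cdot$ or $\langle\cdot,\cdot\rangle$ for inner products. For a matrix, $\|\cdot\|$ is the operator norm and $|\cdot|_{\rm HS}$ the Hilbert--Schmidt norm. The letters $C,C_0,C_1,\dots$ denote \emph{absolute} constants, and $f_1\lesssim f_2$ means $f_1\le Cf_2$. All dependence on $m$ is displayed.

\subsection{Step-two groups}\label{ssec-groups}
Let $\omega:\R^q\times\R^q\to\R^m$ be a skew-symmetric bilinear map whose values span $\R^m$, where $m\ge1$. Let $\G=\R^q\times\R^m$ with the law
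\[
(x,t)\cdot(x',t')=\big(x+x',\,t+t'+\tfrac12\omega(x,x')\big)
\]
and the identity $o$. Define skew-symmetric matrices $J_\lambda$ by $\langle J_\lambda x,v\rangle=\lambda\cdot\omega(x,v)$, and let $J_1,\dots,J_m$ correspond to the standard basis of $\R^m$. After a linear change of the variable $t$, we may assume that
\begin{equation}\label{eq-norm}
|J_\lambda|_{\rm HS}=|\lambda|,\qquad\lambda\in\R^m .
\end{equation}
We set
\[
\|\lambda\|:=\|J_\lambda\|,\qquad\theta:=\max_{|\lambda|=1}\|\lambda\|\le1 .
\]
For $v\in\R^q$, let $\Pi_v$ be the orthogonal projection onto $\{J_\lambda v:\lambda\in\R^m\}$. Its rank is at most $m$, and
\begin{equation}\label{eq-proj}
|\lambda\cdot\omega(y,v)|\le\|\lambda\|\,|v|\,|\Pi_vy|,\qquad y\in\R^q .
\end{equation}

The left- and right-invariant horizontal fields are
\[
X_v=v\cdot\nabla_x+\tfrac12\omega(x,v)\cdot\nabla_t,\qquad
\widetilde X_v=X_v-\omega(x,v)\cdot\nabla_t .
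\]
With $X_i=X_{e_i}$, we write $\nabla f=(X_if)_i=\nabla_xf+\frac12J_{\nabla_tf}\,x$, $\dv V=\sum X_iV_i$, $\Delta=\sum X_i^2$ and $P_h=e^{h\Delta/2}$.

We say that $\G$ is of \emph{generalized H-type} if $J_\lambda^TJ_\lambda=|\lambda|^2\W^2$ for some symmetric matrix $\W\ge0$. This includes the groups of \cite{BL26}, where $\W>0$. In this case $\theta=\|\W\|$ and $\|\lambda\|=\theta|\lambda|$. The top eigenspace $F$ of $\W$ is invariant under the $J_l$, and the $J_l/\theta$ are anticommuting orthogonal complex structures on it. Hence $\dim F\ge\max\{m+1,2^{\lfloor m/2\rfloor}\}$. Since $\theta^2\dim F\le1$ by \eqref{eq-norm}, we get
\begin{equation}\label{eq-theta}
\theta\,m^3\lesssim1\qquad\text{on generalized H-type groups.}
\end{equation}
To treat both cases at once, we put
\[
\kappa:=\begin{cases}C_0&\text{if $\G$ is of generalized H-type,}\\ C_0\,m\log(2m)&\text{otherwise,}\end{cases}
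\]
where $C_0\ge2$ is large enough for Lemmas \ref{lem-M} and \ref{lem-vert} below.

\subsection{An expression of the heat kernel}
Let $B$ be a standard Brownian motion in $\R^q$. Then $P_hf(g)=\E f(g\cdot g_h)$, where $g_h=(B_h,\frac12\int_0^h\omega(B,dB))$. The law $\mu$ of $g_1$ has a smooth density, which we write as
\[
p(x,t)=(2\pi)^{-q/2}e^{-|x|^2/2}\,\rho(x,t).
\]
Put $c_k=(2\pi k)^{-1}$, so that $\sum_{k\ge1}c_k^2=\frac1{24}$. Expanding the Brownian bridge in Fourier series gives L\'evy's representation of the area (see \cite{W01}): $\rho(x,\cdot)$ is the density of
\begin{equation}\label{eq-levy}
\mathbf t=\sum_{k\ge1}c_k\,\omega(\alpha_k-\sqrt2\,x,\ \beta_k),
\end{equation}
where the $\alpha_k,\beta_k$ are independent standard Gaussian vectors in $\R^q$. Given $\alpha$, the vector $\mathbf t$ is centered Gaussian with covariance $M$, where
\[
\lambda^TM\lambda=\sum_{k\ge1}c_k^2\,|J_\lambda(\alpha_k-\sqrt2\,x)|^2 .
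\]
Therefore, as in \cite{W01,DEM16}, the kernel is a mixture of Gaussians:
\begin{equation}\label{eq-mix}
\rho(x,t)=\E\,G_M(t),\qquad G_M(t):=\det(2\pi M)^{-1/2}e^{-t^TM^{-1}t/2}.
\end{equation}
By Lemma \ref{lem-M} the right-hand side is continuous in $(x,t)$, so \eqref{eq-mix} holds everywhere. By the same lemma it may be differentiated in $t$ under the expectation.

Define an $m\times m$ matrix $\NN_x$ and a function $\Psi\ge0$ by
\begin{equation}\label{eq-Psi}
\lambda^T\NN_x\lambda=|\lambda|^2+|J_\lambda x|^2,\qquad
\Psi(x,t)=\max_{\|\lambda\|\le1}\big(\lambda\cdot t-\lambda^T\NN_x\lambda\big).
\end{equation}
Finally, set
\[
\Theta:=\Psi+m^2,\qquad\Lambda:=\nabla_t\log\rho,\qquad a:=-t\cdot\Lambda .
\]

\subsection{Statement of the results}
None of the following bounds involves $q$.

\begin{theorem}\label{thm-ker}
At every point of $\G$ we have
\begin{gather}
e^{-2\kappa\Psi}\le(\det\NN_x)^{1/2}\rho\le e^{Cm^2-\Psi},\label{eq-two}\\
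|\nabla\log\rho|+|J_\Lambda x|\lesssim\kappa^2\,\Theta^{1/2},\label{eq-der}\\
a\ge\frac{\Psi-m^2}{C_1\kappa}.\label{eq-a}
\end{gather}
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm-main}
Let $G$ be a connected Lie group whose Lie algebra satisfies $[\mathfrak g,[\mathfrak g,\mathfrak g]]=0$ and $\dim[\mathfrak g,\mathfrak g]\le m$, where $m\ge1$. For every finite family of left-invariant vector fields on $G$, inequality \eqref{eq-grad} holds for all $f\in C_c^\infty(G)$ with
\[
K=Cm^{20}.
\]
If $G=\G$ is of generalized H-type, and the family consists of $X_1,\dots,X_q$ and any number of constant vertical fields, then \eqref{eq-grad} holds with an absolute constant $K$.
\end{theorem}

The second statement covers all H-type groups and all the operators $\Delta_{\mathbb B}$ of \cite{BL26}.

\begin{corollary}\label{cor-lsi}
In the setting of Theorem \ref{thm-main}, let $\nu_h$ be the heat kernel measure at time $h$, and let $\UU$ be the Gaussian isoperimetric function. For $f\in C_c^\infty(G)$, with $0\le f\le1$ in the second inequality,
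\begin{gather}
\operatorname{Ent}_{\nu_h}(f^2)\le2K^2h\int|\nabla f|^2\,d\nu_h,\label{eq-lsi}\\
\UU\Big(\int f\,d\nu_h\Big)\le\int\UU(f)\,d\nu_h+K^2\sqrt h\int|\nabla f|\,d\nu_h .\label{eq-iso}
\end{gather}
\end{corollary}

The dependence on $m$ cannot be removed.

\begin{prop}\label{prop-low}
For every $m$ there is a group $\G$ with $q=m+1$ on which \eqref{eq-grad} forces $K\ge\sqrt m$, and on which the Poincar\'e constant of $\mu$ is at least $m/4$.
\end{prop}

\begin{remark}
Thus the best constants in \eqref{eq-grad} and \eqref{eq-lsi}, over all groups with a given $m$, lie between two positive powers of $m$. We do not determine the exact powers, and we do not treat groups of higher step.
\end{remark}

Now let $H$ be a separable Hilbert space with orthonormal basis $(e_i)$. Let $\omega:H\times H\to\R^m$ be skew-symmetric and bilinear, with $\sum_{i,j}|\omega(e_i,e_j)|^2<\infty$. This holds for the Cameron--Martin space of every Heisenberg-like group in \cite{DG08}. For independent Brownian motions $B^i$, let $\nu_h$ be the law of
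\[
(x,t)=\Big((B^i_h)_{i\ge1},\ \tfrac12\sum_{i,j}\omega(e_i,e_j)\int_0^hB^i\,dB^j\Big).
\]
A \emph{cylinder function} is a smooth function $f$ of $(x_1,\dots,x_n,t)$, for some $n$, which is bounded together with its derivatives. Its horizontal gradient is $\nabla f=\nabla_xf+\frac12\sum_l\partial_{t_l}f\,J_lx$, where the series $J_lx=\sum_ix_iJ_le_i$ converges in $L^2(\nu_h;H)$.

\begin{corollary}\label{cor-inf}
These measures $\nu_h$ satisfy \eqref{eq-lsi} and \eqref{eq-iso} for cylinder functions, with $K=Cm^{20}$.
\end{corollary}

\section{Proof of Theorem \ref{thm-ker}}\label{sec-ker}

In this section $x$ is fixed, $\NN=\NN_x$, and $\E$ refers to $(\alpha,\beta)$. We first compare the random matrix $M$ with $\NN$. We then show that $\log\rho$ is Lipschitz in $t$, even after a partial conditioning. These two facts give \eqref{eq-two}, and the other estimates follow from it by Jensen's inequality.

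\subsection{Auxiliary estimates}
The next lemma plays the role of the moment comparison in \cite[\S3.2]{BL26}. Put
\[
W_\lambda=\sum_kc_k^2|J_\lambda\alpha_k|^2,\qquad\widehat M=\NN^{-1/2}M\NN^{-1/2}.
\]

\begin{lemma}\label{lem-M}
(i) If $\|\lambda\|\le1$, then $\lambda^TM\lambda\le2W_\lambda+\frac16|J_\lambda x|^2$ and $\E e^{2W_\lambda}\le e^{|\lambda|^2/6}$.

(ii) All moments of $\|\widehat M^{-1}\|$ are finite, uniformly in $x$, and
\[
\E M\le\tfrac1{12}\NN,\qquad\E M^{-1}\le\kappa\,\NN^{-1},\qquad\E(\det M)^{-1}\le e^{Cm^2}(\det\NN)^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\sigma_j$ be the singular values of $J_\lambda$. The first inequality in (i) is immediate. For the second, use $-\frac12\log(1-y)\le y$ on $[0,\frac12]$ to get
\[
\log\E e^{2W_\lambda}=-\tfrac12\sum_{k,j}\log(1-4c_k^2\sigma_j^2)\le\tfrac16|\lambda|^2 .
\]
Also $\lambda^T(\E M)\lambda=\frac1{24}(|\lambda|^2+2|J_\lambda x|^2)$, which gives the first bound in (ii).

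Fix a unit vector $u\in\R^m$. Put $\lambda=\NN^{-1/2}u$ and $Z_u=u^T\widehat Mu=\lambda^TM\lambda$. Then $|\lambda|^2+|J_\lambda x|^2=1$. In an eigenbasis of $J_\lambda^TJ_\lambda$ we have, for $s>0$,
\[
\E e^{-s|J_\lambda(\alpha_k-\sqrt2x)|^2}
=\prod_j(1+2s\sigma_j^2)^{-1/2}\exp\Big(-\sum_j\frac{2s\sigma_j^2x_j^2}{1+2s\sigma_j^2}\Big).
\]
The concave function $\sum_j\log(1+2sw_j)$ attains its minimum over the simplex $\{w\ge0,\ \sum w_j=|\lambda|^2\}$ at an extreme point. Hence the product is at most $(1+2s|\lambda|^2)^{-1/2}$. Since $\sigma_j^2\le|\lambda|^2$ and $e^{-y}\le(1+2y)^{-1/2}$, the whole expression is at most
\[
\big(1+2s|\lambda|^2+4s|J_\lambda x|^2\big)^{-1/2}\le(1+2s)^{-1/2}.
\]
Multiplying over $k$, we obtain
\[
\E e^{-sZ_u}\le\prod_k(1+2sc_k^2)^{-1/2}=\Big(\frac{\sqrt{s/2}}{\sinh\sqrt{s/2}}\Big)^{1/2}\lesssim e^{-\sqrt s/6}.
\]
Markov's inequality with $\sqrt s=1/(12\varepsilon)$ now gives
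\begin{equation}\label{eq-small}
\PP(Z_u\le\varepsilon)\lesssim e^{-1/(144\varepsilon)},\qquad\varepsilon>0 .
\end{equation}

We pass to the smallest eigenvalue by the usual net argument. Part (i) gives $\E e^{Z_u}\le e^{1/3}$, so $\E\exp(\tr\widehat M/m)\le e^{1/3}$ by convexity. Let $0<\varepsilon\le1$. Suppose that $\|\widehat M\|\le m/\varepsilon$ and that $Z_u\le\varepsilon$ for some unit $u$. Then $Z_{u'}\le4\varepsilon$ whenever $|u'-u|\le\varepsilon/\sqrt m$. Taking $u'$ in a net of the sphere, we find
\[
\PP\big(\|\widehat M^{-1}\|\ge1/\varepsilon\big)\lesssim(3\sqrt m/\varepsilon)^m\,e^{-1/(576\varepsilon)}+e^{-1/\varepsilon}.
\]
Thus $\PP(\|\widehat M^{-1}\|\ge y)\lesssim e^{-y/1000}$ for $y\ge Cm\log(2m)$. It follows that all moments are finite, that $\E\|\widehat M^{-1}\|\lesssim m\log(2m)$, and that $\E\|\widehat M^{-1}\|^m\le e^{Cm^2}$.

On a generalized H-type group $\widehat M$ is a scalar matrix, so \eqref{eq-small} gives $\E\|\widehat M^{-1}\|\lesssim1$. This proves (ii) in both cases.
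\end{proof}

\subsection{A lemma on vertical derivatives}
Put $z=\sum_kc_k\beta_k$, and let $\mathcal F$ be the $\sigma$-field generated by $\alpha_1$ and $z$.

\begin{lemma}\label{lem-vert}
For every $0\le\varphi\in C_c^\infty(\R^m)$ we have, almost surely,
\[
\big\|\,\E[\nabla_t\varphi(\mathbf t)\mid\mathcal F]\,\big\|\le\kappa\,\E[\varphi(\mathbf t)\mid\mathcal F].
\]
In particular, $\|\Lambda\|\le\kappa$ everywhere.
\end{lemma}

\begin{proof}
Let $w$ be a standard Gaussian vector in $\R^2$ and let $w_0\in\R^2$. The variable $S=|w+w_0|^2$ has a density $e^{-s/2}\eta(s)$ on $(0,\infty)$, where $\eta$ is a multiple of the Bessel function $I_0(|w_0|\sqrt s)$ and so is nondecreasing. An integration by parts gives
\begin{equation}\label{eq-chi}
\E\,\psi'(S)\le\tfrac12\,\E\,\psi(S),\qquad0\le\psi\in C_c^\infty(\R).
\end{equation}

Suppose now that $\tau\in\R^m$, that $F\subset\R^q$ is a nonzero subspace, and that $I:F\to\R^q$ is a linear isometry with
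\begin{equation}\label{eq-I}
\omega(y,Iy)=|y|^2\tau,\qquad y\in F .
\end{equation}
Put $N=2+\lceil(m+3)/\dim F\rceil$. We claim that
\begin{equation}\label{eq-claim}
\tau\cdot\E[\nabla_t\varphi(\mathbf t)\mid\mathcal F]\le2\pi N\,\E[\varphi(\mathbf t)\mid\mathcal F].
\end{equation}
We may assume $\tau\ne0$. The space
\[
\mathcal V=\Big\{\mathbf y=(y_2,\dots,y_N)\in F^{N-1}:\ \sum_{k=2}^Nc_ky_k=0\Big\}
\]
has dimension at least $m+3$. Embed it isometrically in the space of sequences $(\alpha,\beta)$ by putting $\alpha_k=y_k/\sqrt2$ and $\beta_k=Iy_k/\sqrt2$ for $2\le k\le N$, the other entries being zero. The Gaussian sequence $(\alpha,\beta)$ is the sum of a standard Gaussian vector $\mathbf y\in\mathcal V$ and an independent remainder. Both $\alpha_1$ and $z$ are functions of the remainder alone. Given the remainder, \eqref{eq-levy} and \eqref{eq-I} yield
\[
\mathbf t=t_0+L\mathbf y+Q(\mathbf y)\,\tau,\qquad Q(\mathbf y)=\tfrac12\sum_{k=2}^Nc_k|y_k|^2\ge\tfrac12c_N|\mathbf y|^2,
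\]
with a constant $t_0$ and a linear map $L:\mathcal V\to\R^m$.

Choose a three-dimensional subspace of $\ker L$, and let $d_1\ge d\ge d_3$ be the eigenvalues of $Q$ on it. Some unit combination of the first and third eigenvectors has $Q$-value $d$. Together with the second eigenvector, it spans a plane on which $Q=d\,|\cdot|^2$. Condition also on the component of $\mathbf y$ orthogonal to this plane, and let $w$ be the component in it. Completing the square gives
\[
\mathbf t=t_0'+d\,|w+w_0|^2\,\tau
\]
with constants $t_0'$ and $w_0$. Since $(2d)^{-1}\le2\pi N$, inequality \eqref{eq-chi} proves \eqref{eq-claim}.

In general, take unit vectors $v,v'\in\R^q$, and let $F=\R v$, $Iv=v'$ and $\tau=\omega(v,v')$. Then $N=m+5$. Since $\|\lambda\|=\sup_{v,v'}\lambda\cdot\omega(v,v')$, a countable dense set of pairs gives the lemma.

On a generalized H-type group, let $F$ be the top eigenspace of $\W$, and let $I=J_u/\theta$ with $|u|=1$. Then \eqref{eq-I} holds with $\tau=\theta u$, and $N\le4$. We conclude by $\|\lambda\|=\theta|\lambda|$.

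Finally, taking expectations gives $\|\int\varphi\,\nabla_t\rho\,dt\|\le\kappa\int\varphi\rho\,dt$ for all $\varphi\ge0$. Hence $\|\Lambda\|\le\kappa$.
\end{proof}

\subsection{Bounds of $\rho$}
Let $\lambda_*$ be the unique maximizer in \eqref{eq-Psi}. Write $t=t_1+t_2$ with $t_1=2\NN\lambda_*$. The first-order condition says that $\lambda_*\cdot t_2=\max_{\|\lambda\|\le1}\lambda\cdot t_2=:\|t_2\|_*$. Hence
\begin{equation}\label{eq-split}
\Psi=\lambda_*^T\NN\lambda_*+\|t_2\|_*,\qquad\lambda_*\cdot t\ge\Psi .
\end{equation}

By \eqref{eq-mix}, Jensen's inequality, the concavity of $\log\det$ and Lemma \ref{lem-M}(ii),
\[
\log\rho(x,t_1)\ge-\tfrac12\,t_1^T(\E M^{-1})t_1-\tfrac12\log\det(2\pi\,\E M)
\ge-2\kappa\,\lambda_*^T\NN\lambda_*-\tfrac12\log\det\NN .
\]
Lemma \ref{lem-vert} gives $\log\rho(x,t)\ge\log\rho(x,t_1)-\kappa\|t_2\|_*$. With \eqref{eq-split}, this proves the lower bound in \eqref{eq-two}.

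For the upper bound we use
\begin{equation}\label{eq-dual}
\mathcal E:=t^TM^{-1}t\ge2\lambda\cdot t-\lambda^TM\lambda,\qquad\lambda\in\R^m,
\end{equation}
with $\lambda=\lambda_*$. The Cauchy--Schwarz inequality and Lemma \ref{lem-M} give
\[
\rho(x,t)\le\big(\E(\det M)^{-1}\big)^{1/2}\exp\big(-\lambda_*\cdot t+\tfrac1{12}\lambda_*^T\NN\lambda_*\big)
\le(\det\NN)^{-1/2}e^{Cm^2-\Psi}.
\]

\subsection{Estimates for the derivatives}
For a function $W$ of $\alpha$, let
\[
\E_tW:=\rho(x,t)^{-1}\,\E[W\,G_M(t)]
\]
be its conditional expectation given $\mathbf t=t$. Differentiating \eqref{eq-mix} shows that $a=\E_t\mathcal E$.

By the Jensen and Cauchy--Schwarz inequalities,
\[
e^{\E_tW}\le\rho^{-1}\big(\E e^{2W}\big)^{1/2}\big(\E(\det M)^{-1}\big)^{1/2},\qquad
e^{a/2}\le\rho^{-1}\big(\E(\det M)^{-1}\big)^{1/2}.
\]
The lower bound in \eqref{eq-two} and Lemma \ref{lem-M}(ii) therefore give
\begin{equation}\label{eq-post}
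\E_tW\le C\kappa\Theta+\tfrac12\log\E e^{2W},\qquad a\lesssim\kappa\Theta .
\end{equation}

\emph{Proof of \eqref{eq-a}.} Apply \eqref{eq-post} to $W_{\lambda_*}$. By Lemma \ref{lem-M}(i) and \eqref{eq-split}, we get $\E_t[\lambda_*^TM\lambda_*]\le C_1\kappa\Theta$. Now use \eqref{eq-dual} with $\lambda=\varepsilon\lambda_*$ and $\varepsilon=(C_1\kappa)^{-1}$:
\[
a\ge2\varepsilon\Psi-\varepsilon^2C_1\kappa\Theta=\varepsilon(\Psi-m^2).
\]

\emph{Proof of \eqref{eq-der}.} Fix a unit vector $v\in\R^q$ and $0\le\varphi\in C_c^\infty(\R^m)$. We first show that
\begin{equation}\label{eq-Y}
\E\big[|Y|\,\varphi(\mathbf t)\big]\lesssim\int\varphi\,(\kappa\Theta)^{1/2}\rho\,dt
\qquad\text{for }Y=\Pi_v\alpha_1,\ \ \Pi_vz,\ \ \langle\beta_1,v\rangle .
\end{equation}
For the first choice, apply \eqref{eq-post} to $W=|\Pi_v\alpha_1|^2/8$, for which $\E e^{2W}\le2^{m/2}$. The other two are images of $\beta$ under linear maps of norm at most $1$ on $\ell^2$ and of rank at most $m$. Given $\alpha$ and $\mathbf t=t$, the sequence $\beta$ is Gaussian. Its covariance is at most the identity, and its mean has $\ell^2$-norm $\sqrt{\mathcal E}$. Hence the conditional expectation of $|Y|$ given $\mathbf t=t$ is at most $\sqrt a+\sqrt m$, and \eqref{eq-Y} follows from \eqref{eq-post}.

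Next, \eqref{eq-proj} and Lemma \ref{lem-vert} give
\begin{equation}\label{eq-om}
\big|\E[\omega(y,v)\cdot\nabla_t\varphi(\mathbf t)]\big|\le\kappa\,\E\big[|\Pi_vy|\,\varphi(\mathbf t)\big]
\qquad\text{for }y=z,\ \alpha_1 .
\end{equation}
Differentiating \eqref{eq-levy} with respect to $x$, we find
\[
\int\varphi\;v\cdot\nabla_x\rho\,dt=\sqrt2\,\E[\omega(z,v)\cdot\nabla_t\varphi(\mathbf t)].
\]
A Gaussian integration by parts in $\beta_1$, in the direction $v$, gives
\[
c_1^{-1}\,\E[\langle\beta_1,v\rangle\varphi(\mathbf t)]
=\E[\omega(\alpha_1,v)\cdot\nabla_t\varphi(\mathbf t)]+\sqrt2\int\varphi\,\langle J_\Lambda x,v\rangle\,\rho\,dt .
\]
Insert \eqref{eq-om} and \eqref{eq-Y} in these two identities. Since $\varphi$ and $v$ are arbitrary, both $|\nabla_x\log\rho|$ and $|J_\Lambda x|$ are $\lesssim\kappa^{3/2}\Theta^{1/2}$. As $\nabla\log\rho=\nabla_x\log\rho+\frac12J_\Lambda x$, this proves \eqref{eq-der} and completes the proof of Theorem \ref{thm-ker}. \qed

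\section{Gradient estimates on $\G$}\label{sec-grad}

Fix a unit vector $e\in\R^q$. For $f\in C_c^\infty(\G)$,
\begin{equation}\label{eq-start}
X_eP_1f(o)=\int\widetilde X_ef\,d\mu=\int X_ef\,d\mu-\int\omega(x,e)\cdot\nabla_tf\,d\mu .
\end{equation}
The task is to bound the last integral by the horizontal gradient.

\subsection{A weighted inequality}
The distance to $o$ is typically at least of order $\sqrt q$, so it cannot serve as a weight. We use instead
\[
r:=\big(\Theta+\langle Ax,x\rangle\big)^{1/2}\ge1,\qquad
A:=\tfrac12\Big(\Pi_e+\frac1m\sum_{l=1}^mJ_l^TJ_l\Big).
\]
Note that $0\le A\le\mathrm{Id}$ and $\tr A\le m$.

The maximizer $\lambda_*$ is unique, so $\Psi$ is of class $C^1$, with $\nabla_t\Psi=\lambda_*$ and $\nabla_x\Psi=-2J_{\lambda_*}^TJ_{\lambda_*}x$. Also $\|\lambda_*\|\le1$, and $|J_{\lambda_*}x|^2\le\Psi$ by \eqref{eq-split}. Thus $|\nabla\Psi|\le\frac52\sqrt\Psi$, and
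\begin{equation}\label{eq-r}
|\nabla r|\le2,\qquad|\omega(x,e)\cdot\nabla_tr|\le\tfrac12 .
\end{equation}
Moreover $\int a\,d\mu=m$, because $\mathbf t^TM^{-1}\mathbf t$ has the law $\chi^2_m$. So \eqref{eq-a} gives
\begin{equation}\label{eq-mom}
\int r^2\,d\mu\lesssim\kappa m^2 .
\end{equation}

We shall use the cutoffs $\zeta_n(x,t)=\zeta(x/n,t/n^2)$, where $\zeta\in C_c^\infty(\G)$, $0\le\zeta\le1$ and $\zeta=1$ near $o$. They satisfy $\zeta_n\to1$ pointwise and $\nabla\zeta_n\to0$ uniformly.

\begin{prop}\label{prop-U}
Let $R\ge C_2\kappa^7m$. For every smooth bounded $f$ with bounded $\nabla f$,
\[
\int_{\{r\ge2R\}}r\,|f|\,d\mu\lesssim\kappa^7\int|\nabla f|\,d\mu+R^2e^{-R}\int|f|\,d\mu .
\]
\end{prop}

\begin{proof}
The heat kernel at time $h$ is $h^{-q/2-m}p(x/\sqrt h,t/h)$. So the heat equation reads
\[
\Delta p+x\cdot\nabla_xp+2t\cdot\nabla_tp+(q+2m)p=0 .
\]
Since $\langle x,\nabla\rho\rangle=x\cdot\nabla_x\rho$, this is equivalent to $\Delta\rho-\langle x,\nabla\rho\rangle=2(a-m)\rho$. In other words,
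\[
\dv(p\,\nabla\log\rho)=2(a-m)\,p,
\]
an identity in which $q$ no longer appears.

Let $V=C_3\kappa^5\,\nabla\log\rho-Ax$. Using $|Ax|^2\le\langle Ax,x\rangle$, we get
\begin{align*}
p^{-1}\dv(pV)&=2C_3\kappa^5(a-m)+\langle Ax,x\rangle-\tr A-\langle Ax,\nabla\log\rho\rangle\\
&\ge2C_3\kappa^5(a-m)+\tfrac12\langle Ax,x\rangle-m-\tfrac12|\nabla\log\rho|^2 .
\end{align*}
By \eqref{eq-der} and \eqref{eq-a}, we can fix $C_3$ so that
\[
p^{-1}\dv(pV)\ge\tfrac12r^2-C\kappa^5m^2,\qquad|V|\lesssim\kappa^7r .
\]

Put $w(r)=r^{-1}e^{-(2R-r)_+}$. Then $rw\le1$, and $|\nabla(w(r))|\le4w$ by \eqref{eq-r}. Integrate $\dv(pV)$ against $|f|\,w(r)\,\zeta_n$ and let $n\to\infty$, using \eqref{eq-mom}. This yields
\[
\int|f|\,w(r)\big(\tfrac12r^2-C\kappa^5m^2-C\kappa^7r\big)\,d\mu\lesssim\kappa^7\int|\nabla f|\,d\mu .
\]
If $C_2$ is large, the bracket is at least $r^2/4$ for $r\ge R$, and at least $-R^2$ for $r\le R$. It remains to note that $w=1/r$ for $r\ge2R$ and that $w\le e^{-R}$ for $r\le R$.
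\end{proof}

\subsection{The gradient at the identity}

\begin{prop}\label{prop-o}
Let $R\ge C_2\kappa^7m$. For $f\in C_c^\infty(\G)$ and $c\in\R$,
\begin{gather}
|\nabla P_1f(o)|\lesssim\big(\kappa^9+\theta\kappa^2mR^2\big)\int|\nabla f|\,d\mu+\kappa^2R^2e^{-R}\int|f-c|\,d\mu,\label{eq-o1}\\
|\nabla P_1f(o)|\lesssim\kappa^3m\,\sup|f| .\label{eq-o2}
\end{gather}
\end{prop}

\begin{proof}
We have $\widetilde X_e\log p=-\langle x,e\rangle+X_e\log\rho-\langle J_\Lambda x,e\rangle$. By \eqref{eq-der} and \eqref{eq-mom}, the norm of this function in $L^1(\mu)$ is $\lesssim\kappa^3m$. Integrating by parts in \eqref{eq-start} gives \eqref{eq-o2}.

For \eqref{eq-o1}, take a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,2R]$, $\chi=0$ on $[2R+1,\infty)$ and $|\chi'|\le2$. We split the last integral of \eqref{eq-start} by means of $\chi=\chi(r)$ and $1-\chi$.

\emph{The central part.} We have $[X_i,X_j]=\omega(e_i,e_j)\cdot\nabla_t$. Together with \eqref{eq-norm}, this gives $\partial_{t_l}=2\sum_{i,j}\langle J_le_i,e_j\rangle X_iX_j$. Put $b=\chi(r)\,\omega(x,e)\in\R^m$. Then
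\[
\int b\cdot\nabla_tf\,d\mu=-2\int\langle\xi,\nabla f\rangle\,d\mu,
\]
where
\[
\xi=\chi'(r)\,J_{\omega(x,e)}\nabla r+\chi(r)\sum_lJ_lJ_l^Te+J_b(\nabla\log\rho-x).
\]
By \eqref{eq-proj} and the definition of $A$, we have $|\omega(x,e)|\le\theta|\Pi_ex|\le2\theta r$ and $|J_bx|\le\sqrt{2m}\,|b|\,r$. Also $|\sum_lJ_lJ_l^Te|\le m\theta^2$. Since $\xi$ vanishes for $r\ge2R+1$, estimates \eqref{eq-der} and \eqref{eq-r} give $|\xi|\lesssim\theta\kappa^2mR^2$.

\emph{The outer part.} Replace $f$ by $f-c$ and integrate by parts in $t$:
\[
\int(1-\chi)\,\omega(x,e)\cdot\nabla_tf\,d\mu
=-\int(f-c)\Big[(1-\chi)\langle J_\Lambda x,e\rangle-\chi'(r)\,\omega(x,e)\cdot\nabla_tr\Big]d\mu .
\]
The bracket vanishes for $r<2R$. By \eqref{eq-der} and \eqref{eq-r}, its absolute value is $\lesssim\kappa^2r$. Now apply Proposition \ref{prop-U} to $f-c$.

Since $e$ is arbitrary, the two parts together prove \eqref{eq-o1}.
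\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
We begin with the group $\G$. It was observed in \cite{BBBC08} that \eqref{eq-grad} implies a Cheeger inequality. We use that implication to absorb the last term of \eqref{eq-o1}.

Fix $f\in C_c^\infty(\G)$ and $\varepsilon>0$. The formula
\begin{equation}\label{eq-comm}
X_vP_hf(g)=\E\big[\big(X_vf+\omega(v,B_h)\cdot\nabla_tf\big)(g\cdot g_h)\big]
\end{equation}
shows that $\nabla P_hf$ is bounded for $h\le1$. Hence
\[
K_\varepsilon:=\sup_{g\in\G,\ 0<h\le1}\frac{|\nabla P_hf(g)|}{P_h|\nabla f|(g)+\varepsilon}<\infty .
\]
Let $\varphi\in C_c^\infty(\G)$ with $|\varphi|\le1$. By It\^o's formula,
\[
P_h(f\varphi)-P_hf\,P_h\varphi=\int_0^hP_s\langle\nabla P_{h-s}f,\nabla P_{h-s}\varphi\rangle\,ds .
\]
After a translation and a dilation, \eqref{eq-o2} gives $|\nabla P_{h-s}\varphi|\lesssim\kappa^3m\,(h-s)^{-1/2}$. Taking the supremum over $\varphi$, we obtain for $h\le1$
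\[
P_h\big|f-P_hf(g)\big|(g)\lesssim\kappa^3m\sqrt h\,K_\varepsilon\big(P_h|\nabla f|(g)+\varepsilon\big).
\]
In the same way, \eqref{eq-o1} becomes
\[
|\nabla P_hf(g)|\lesssim\big(\kappa^9+\theta\kappa^2mR^2\big)P_h|\nabla f|(g)
+\frac{\kappa^2R^2e^{-R}}{\sqrt h}\,P_h\big|f-P_hf(g)\big|(g).
\]
Combining the two, and using $\kappa^5m\le R$, we get
\[
K_\varepsilon\le C\big(\kappa^9+\theta\kappa^2mR^2\big)+CR^3e^{-R}K_\varepsilon .
\]
Choose $R=C_4\kappa^7m$ with $C_4\ge C_2$ so large that $CR^3e^{-R}\le\frac12$. Absorb the last term and let $\varepsilon\to0$. This proves \eqref{eq-grad} on $\G$ for $h\le1$, and by dilation for all $h$, with
\begin{equation}\label{eq-K}
K\lesssim\kappa^9+\theta\kappa^{16}m^3 .
\end{equation}
In general the right-hand side is $\lesssim m^{19}\log^{16}(2m)\lesssim m^{20}$. On generalized H-type groups it is $\lesssim1$, by \eqref{eq-theta}.

The inequality extends to all smooth $f$ such that $f$ and $\nabla f$ grow at most polynomially. Indeed, apply it to $f\zeta_n$ and let $n\to\infty$. This is allowed because $p$ and $\widetilde X_ep$ are integrable against polynomials, by \eqref{eq-der} and the bound $\Psi\le|t|^2/4$.

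Now let $G$ and $Y_1,\dots,Y_q$ be as in the theorem. Put $Y_v=\sum v_iY_i$ and $\omega(v,v')=[Y_v,Y_{v'}]$. If $\omega=0$, then $\nabla$ commutes with $P_h$ and we may take $K=1$. Otherwise the values of $\omega$ span a central subspace of dimension at most $m$, and $\omega$ defines a group $\G$. The map $(v,t)\mapsto Y_v+t$ is a homomorphism of Lie algebras. It induces a homomorphism $\pi:\G\to G$ with
\[
X_i(f\circ\pi)=(Y_if)\circ\pi,\qquad P_h(f\circ\pi)=(P_hf)\circ\pi .
\]
This gives \eqref{eq-grad} at the identity of $G$, and hence everywhere by left translation. Finally, adding vertical fields to a generalized H-type group replaces $\W$ by $\W\oplus0$ in this construction, so the lifted group is again of generalized H-type. \qed

\subsection{Proof of Proposition \ref{prop-low}}
We adapt the test function of Driver and Melcher \cite{DM05}. Write $x=(x_0,x')\in\R\times\R^m$, and let $\omega(x,v)=x_0v'-v_0x'$; the normalization \eqref{eq-norm} plays no role here. Put
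\[
f(x,t)=x_0+\frac2m\,x'\cdot t .
\]
Then, for $1\le j\le m$,
\[
X_0f=1-\frac{|x'|^2}m,\qquad\widetilde X_0f=1+\frac{|x'|^2}m,\qquad X_jf=\frac2m\Big(t_j+\frac{x_0x_j}2\Big).
\]
Under $\mu$, the variable $t_j+x_0x_j/2=\int_0^1B^0\,dB^j$ has second moment $\frac12$. Hence
\[
\int|\nabla f|^2\,d\mu=\frac2m+\frac2m=\frac4m,\qquad X_0P_1f(o)=\int\widetilde X_0f\,d\mu=2 .
\]
By the Cauchy--Schwarz inequality, $K\ge\sqrt m$. Moreover $\rho$ is even in $t$, so the covariance of $f$ and $x_0$ equals $1$. Thus $\operatorname{Var}_\mu f\ge1$, and the Poincar\'e constant is at least $m/4$. \qed

\subsection{Proof of Corollaries \ref{cor-lsi} and \ref{cor-inf}}
Corollary \ref{cor-lsi} follows by the semigroup arguments of \cite{BL96,BBBC08}, which we recall in order to track the constants. By \eqref{eq-comm} and the extension above, \eqref{eq-grad} applies to all the functions that occur.

Let $u=f^2+\varepsilon$. By \eqref{eq-grad} and the Cauchy--Schwarz inequality,
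\[
P_h(u\log u)-P_hu\log P_hu=\frac12\int_0^hP_s\frac{|\nabla P_{h-s}u|^2}{P_{h-s}u}\,ds
\le\frac{K^2h}2\,P_h\frac{|\nabla u|^2}u .
\]
Letting $\varepsilon\to0$ gives \eqref{eq-lsi}.

Next let $u=\varepsilon+(1-2\varepsilon)f$ and $\Phi(s)=P_s\,\UU(P_{h-s}u)$. Since $\UU\,\UU''=-1$,
\[
-\Phi'(s)=\frac12P_s\frac{|\nabla P_{h-s}u|^2}{\UU(P_{h-s}u)},\qquad
-(\Phi^2)'(s)\ge\big(P_s|\nabla P_{h-s}u|\big)^2\ge K^{-2}|\nabla P_hu|^2 .
\]
Integrating the second relation gives $|\nabla P_hu|\le Kh^{-1/2}\,\UU(P_hu)$ for every $h$. Inserting this and \eqref{eq-grad} in the first relation, we get $-\Phi'(s)\le\frac12K^2(h-s)^{-1/2}P_h|\nabla u|$. Integrate over $[0,h]$ and let $\varepsilon\to0$ to obtain \eqref{eq-iso}.

For Corollary \ref{cor-inf}, let $f$ depend on $(x_1,\dots,x_n,t)$. For $N\ge n$, let $Q_N$ be the projection onto the span of $e_1,\dots,e_N$. The restriction of $\omega$ to this span defines a group $\R^N\times\R^m$ whose commutator has dimension at most $m$. By Corollary \ref{cor-lsi} and a cutoff, $f$ satisfies both inequalities on this group, with $K=Cm^{20}$ independent of $N$.

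The heat kernel measure of this group is the law of $(Q_Nx,t^N)$, where $t^N$ is the partial sum of $t$ over $i,j\le N$. The horizontal gradient of $f$ on it is $\nabla_xf+\frac12\sum_l\partial_{t_l}f\,Q_NJ_lQ_Nx$. Since the $J_l$ are Hilbert--Schmidt, $t^N\to t$ and $Q_NJ_lQ_Nx\to J_lx$ in $L^2$. As $f$ and its derivatives are bounded and continuous, every term in \eqref{eq-lsi} and \eqref{eq-iso} converges when $N\to\infty$. \qed

\end{document}
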